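\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\nor}{\vec N}
\newcommand{\tang}{\vec T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Grayson's theorem for powers of curvature]{Distance comparison and Grayson's theorem for curves moving by powers of curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The chord-arc estimate of Andrews and Bryan for curve shortening flow is extended to embedded closed curves moving with speed $|k|^{\alpha-1}k$, for every $\alpha>1/3$. Both this range and the exponential rate in the estimate are optimal. The main step is to show that, for every $\alpha>0$, an embedded curve becomes strictly convex before it becomes singular. Thus Grayson's theorem holds for all $\alpha>1/3$, and under the affine flow every embedded curve shrinks to an elliptical point.
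\end{abstract}

\maketitle

\section{Introduction}

Fix $\alpha>0$ and write $\beta(k)=|k|^{\alpha-1}k$. Given a smooth embedding $X_0:S^1\to\RR^2$, we study the problem
\begin{equation}\label{eq:flow}
\frac{\partial X}{\partial\tau}=-\beta(k)\nor,\qquad X(\cdot,0)=X_0,
\end{equation}
where $\nor$ is the outward unit normal and the curvature $k$ is positive on circles. The case $\alpha=1$ is curve shortening flow, and $\alpha=1/3$ is its affine invariant analogue. For $\alpha\ne1$ the equation is degenerate or singular where $k=0$, so we work with curves of class $C^2$. The Appendix gives the precise definition. It also shows that there is a unique solution on a finite maximal interval $[0,\omega)$, that it stays embedded, and that its curvature is unbounded as $\tau\to\omega$.

For $\alpha=1$, Gage and Hamilton \cite{GH} proved that convex curves shrink to round points, and Grayson \cite{Gr} proved that embedded curves become convex. Hamilton \cite{Ha} and Huisken \cite{Hu} found shorter proofs based on isoperimetric estimates. Andrews and Bryan \cite{AB1} strengthened Huisken's comparison of chords with arcs until it controlled the curvature and its rate of convergence. Such comparisons are now known on surfaces \cite{Ed,BLZ} and with free boundary \cite{LZ}, again for speed equal to curvature.

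For other powers the convex theory is well developed. Convex curves become round if $\alpha>1/3$ \cite{A98,A03} and elliptical if $\alpha=1/3$ \cite{ST,A96}, while for $\alpha<1/3$ their isoperimetric ratio can be unbounded \cite{A02}. The closest earlier work on non-convex curves is that of Angenent, Sapiro and Tannenbaum \cite{AST}. They showed that under the affine flow an embedded curve shrinks to a point and its total absolute curvature tends to $2\pi$; see \cite[Chapter 8]{CZ} for related results when $\alpha<1$. Eventual convexity in the affine case is sometimes attributed to \cite{AST}, for instance in \cite{AN}. It is a stronger statement, however, and we know of no earlier proof of it for any $\alpha\neq1$.

Here we prove eventual convexity for all $\alpha>0$, and the Andrews--Bryan estimate for exactly those powers for which it can hold. When $\alpha\geq1$ their comparison function turns out to remain a barrier, because of a determinant inequality in the second variation of distance. When $\alpha<1$ the argument is different. A comparison for exterior chords bounds the curvature from below. A comparison of the solution with nearby copies of itself shows that a concave arc can only be opposite a more strongly convex one. This keeps the curve thick enough for fast diffusion to remove the concave arcs before time $\omega$. Once the curve is convex we use the theorems of Andrews.

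We normalize as in \cite{AB1}. With $L(\tau)$ the length, put
\[
F=\frac{2\pi}{L}X,\qquad t=\int_0^\tau\left(\frac{2\pi}{L}\right)^{1+\alpha}d\tau',
\]
and let $[0,T)$ be the range of $t$. The curves $F(\cdot,t)$ have length $2\pi$ and satisfy
\begin{equation}\label{eq:norm}
\frac{\partial F}{\partial t}=\overline{|k|^{1+\alpha}}\,F-\beta(k)\nor,
\end{equation}
where $k$ is now their curvature and the bar denotes the average with respect to arc length.

\section{Distance comparison for embedded curves}\label{sec:dist}

Let $d$ be the length of the chord joining two points of a curve. Unless otherwise stated, $\ell$ is the length of the shorter arc between them. We write $\Gamma_\tau=X(S^1,\tau)$, $\Omega_\tau$ for the open region it encloses, and $r(\tau)$ for the inradius of $\Omega_\tau$. Positive constants $c,C$ may depend on $\alpha$ and $X_0$. The comparison function of \cite{AB1} is
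\[
f(\ell,\sigma)=2e^{\sigma}\arctan\left(e^{-\sigma}\sin(\ell/2)\right).
\]
It is concave in $\ell\in[0,2\pi]$ and increases with $\sigma$ to the profile $2\sin(\ell/2)$ of the unit circle.

\begin{theorem}\label{thm:main}
Let $F$ be the solution of \eqref{eq:norm} starting from a smooth embedded closed curve.
\begin{enumerate}
\item[(a)] If $\alpha>1/3$, then $T=\infty$ and there is $\bar t\in\RR$ such that, for all pairs of points and all $t\geq0$,
\begin{equation}\label{eq:main}
d\geq f\left(\ell,\tfrac{3\alpha-1}{2}\,t-\bar t\right).
\end{equation}
In particular $k^2\leq1+2e^{2\bar t-(3\alpha-1)t}$.
\item[(b)] If $\alpha\geq1$ and $d\geq f(\ell,-t_0)$ initially, as is the case for all large $t_0$, then $d\geq f(\ell,t-t_0)$ for all $t\in[0,T)$.
\item[(c)] The coefficient $(3\alpha-1)/2$ in \eqref{eq:main} cannot be increased. For each $\alpha\leq1/3$ there are solutions satisfying no estimate $d\geq f(\ell,\sigma(t))$ with $\sigma(t)\to\infty$ as $t\to T$.
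\end{enumerate}
\end{theorem}

For $\alpha=1$, parts (a) and (b) reduce to the theorem of \cite{AB1}. The constant in (b) is read off from the initial curve, whereas our proof of (a) gives no explicit value for $\bar t$. Part (a) rests on the following result.

\begin{theorem}\label{thm:convex}
For every $\alpha>0$ and every smooth embedding $X_0$, the curve $\Gamma_\tau$ is smooth and has positive curvature for all $\tau$ sufficiently close to $\omega$.
\end{theorem}

This section treats $\alpha\geq1$. We start with some elementary remarks. On an arc where $|k|\leq\Lambda$, projection onto the tangent at the midpoint gives $d\geq\ell-\Lambda^2\ell^3/24$. As an arc of a $C^2$ curve shrinks to a point, $d=\ell-k^2\ell^3/24+o(\ell^3)$. Since $f=\ell-(1+2e^{-2\sigma})\ell^3/24+O(\ell^5)$, the inequality $d\geq f(\ell,\sigma)$ implies $k^2\leq1+2e^{-2\sigma}$.

Next let $\Psi$ be continuous, with $\Psi(x)<x$ for $x>0$ and $\Psi(x)/x\to0$ at infinity, and suppose $(x-\Psi(x))/x^3$ has a positive limit at $0$. Given $c$ and $\Lambda$, all large $K$ satisfy
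\begin{equation}\label{eq:init}
K^{-1}\Psi(K\ell)\leq\max\{c\ell,\ \ell-\Lambda^2\ell^3/24\}\qquad\text{for all }\ell\geq0.
\end{equation}
Indeed $\Psi(x)\leq cx$ beyond some $x_1$, and $(x-\Psi(x))/x^3$ has a positive lower bound on $(0,x_1]$. Taking $\Psi(x)=2\arctan(x/2)$ and $K=e^{-\sigma}$, we see that a curve of length $2\pi$ with $|k|\leq\Lambda$ and $d\geq c\ell$ satisfies $d\geq f(\ell,\sigma)$ for all $\sigma\leq\sigma_0(c,\Lambda)$.

The next lemma contains all the two-point calculations we need. In it, $\ell$ may be the length of any arc from $p$ to $q$.

\begin{lemma}\label{lem:two}
Suppose that at a time $\tau>0$ the function $d-\psi(\ell)$ has a local minimum at $(p,q)$, where $d>0$. Assume that $\psi$ is $C^2$, that $\psi'(\ell)=\cos\theta$ with $0<\theta\leq\pi/2$, and that $B=-\psi''(\ell)\geq0$. Then under \eqref{eq:flow}
\[
\partial_\tau\ell\leq-\frac{(2\theta)^{1+\alpha}}{\ell^{\alpha}},\qquad
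\partial_\tau d\geq
\begin{cases}
-2^{1+\alpha}B^\alpha\sin^{1-\alpha}\theta,&\alpha\leq1,\\
-d\,(4B/d)^{(1+\alpha)/2},&\alpha\geq1.
\end{cases}
\]
If the open chord lies in $\Omega_\tau$, then also $|\nor_p+\nor_q|=2\cos\theta$ and $k_p+k_q\leq4B/\sin\theta$.
\end{lemma}

\begin{proof}
Let $w=(X(q)-X(p))/d$. The first variation gives $\langle w,\tang_p\rangle=\langle w,\tang_q\rangle=\cos\theta$. The component of $\tang$ orthogonal to $w$ has mean zero on the arc, so $\tang=\pm w$ somewhere on it. Hence $\int_p^q|k|\,ds\geq2\theta$, and H\"older's inequality gives the bound on $\partial_\tau\ell=-\int_p^q|k|^{1+\alpha}ds$.

We have $\partial_\tau d=\beta(k_p)\langle w,\nor_p\rangle-\beta(k_q)\langle w,\nor_q\rangle$. If $\tang_p=\tang_q$, moving both points forward at unit speed gives the second variation $(k_p-k_q)\langle w,\nor_p\rangle\geq0$. Then $\partial_\tau d\geq0$, since $\beta$ is increasing.

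Otherwise $\langle w,\nor_q\rangle=-\langle w,\nor_p\rangle=\pm\sin\theta$. An interior chord falls under this case, with the plus sign. Put $x=k_p\langle w,\nor_q\rangle$, $y=k_q\langle w,\nor_q\rangle$ and $A=\sin^2\theta/d$. Then $\partial_\tau d=-\sin^{1-\alpha}\theta\,(\beta(x)+\beta(y))$, and the Hessian in the arc length parameters is
\[
\begin{pmatrix}A+B-x&A-B\\A-B&A+B-y\end{pmatrix}\geq0 .
\]
The vector $(1,-1)$ gives $x+y\leq4B$, which yields the last assertion. To bound $\beta(x)+\beta(y)$ we may assume $x\geq y$ and $x+y>0$.

If $\alpha\leq1$, then $\beta(x)+\beta(y)\leq2(2B)^\alpha$, by concavity when $y\geq0$ and by subadditivity when $y<0$.

If $\alpha\geq1$, put $\kappa=2\sqrt{AB}$. The determinant gives
\begin{equation}\label{eq:det}
(A+B)(x+y)\leq\kappa^2+xy .
\end{equation}
Thus $0\leq(A+B-x)(x+y)\leq\kappa^2-x^2$, so $x\leq\kappa$. We claim that $\beta(x)+\beta(y)\leq4B\kappa^{\alpha-1}$, which is the stated estimate. This is immediate when $y\geq0$. When $y<0$, put $u=x/\kappa$ and $v=-y/\kappa$, so that $0<v<u\leq1$. The inequality $\alpha\sinh z\leq\sinh\alpha z$ for $z\geq0$ shows that $\operatorname{artanh}u-\operatorname{artanh}u^\alpha$ is nondecreasing on $(0,1)$. The subtraction formula for $\tanh$ and \eqref{eq:det} now give
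\[
u^\alpha-v^\alpha\leq\frac{u^\alpha-v^\alpha}{1-u^\alpha v^\alpha}\leq\frac{u-v}{1-uv}\leq\frac{\kappa}{A+B}\leq\frac{4B}{\kappa}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Write $f=f(\ell,\sigma)$ with $\sigma=t-t_0$, and use a prime and a dot for its two partial derivatives. Put $B=-f''$ and $f'=\cos\theta$, for $0<\ell\leq\pi$. With $P=1+e^{-2\sigma}\sin^2(\ell/2)$ one finds
\[
f'=\frac{\cos(\ell/2)}{P},\qquad \dot f=f-\frac{2\sin(\ell/2)}{P}>0,\qquad
f-4B-\dot f=\frac{4f'\,(f'-\cos(\ell/2))}{\sin(\ell/2)} .
\]
As in \cite{AB1}, convexity of $\arccos^2$ gives $\theta^2\geq\ell^2/4-\ell(f'-\cos(\ell/2))/\sin(\ell/2)$. Setting $\lambda=\ell f'/f\in[0,1]$ and $M=1-\lambda+\lambda(2\theta/\ell)^2$, we obtain
\begin{equation}\label{eq:AB}
fM\geq4B+\dot f .
\end{equation}
Also $M\geq1$, since $2\theta\geq\ell$. Let $m=(1+\alpha)/2\geq1$. Jensen's inequality and \eqref{eq:AB} give
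\begin{equation}\label{eq:jensen}
\begin{split}
(f-\ell f')+\ell f'\left(\frac{2\theta}{\ell}\right)^{2m}-f\left(\frac{4B}{f}\right)^m
&\geq fM^m-4BM^{m-1}\\
&\geq M^{m-1}\dot f\geq\dot f .
\end{split}
\end{equation}

Fix $t_1<T$. On $[0,t_1]$ the quantities $B/d$ and $\overline{|k|^{1+\alpha}}$ are bounded, and $\overline{|k|^{1+\alpha}}\geq1$ because $\overline{k}=1$. Suppose that $Z=d-f+\eps e^{C_1t}$ vanishes for a first time in $(0,t_1]$. The two points are then distinct. Since $f$ is symmetric about $\ell=\pi$, Lemma \ref{lem:two} applies even if they are antipodal. It gives
\[
0\geq\partial_tZ\geq\overline{|k|^{1+\alpha}}\,(d-\ell f')+\ell f'\left(\frac{2\theta}{\ell}\right)^{2m}-d\left(\frac{4B}{d}\right)^m-\dot f+C_1\eps e^{C_1t}.
\]
Replacing $d$ by $f=d+\eps e^{C_1t}$ changes the right side by at most $C_2\eps e^{C_1t}$, with $C_2$ independent of $\eps$ and $C_1$. If $C_1>C_2$, this contradicts \eqref{eq:jensen}. Let $\eps\to0$.
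\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex} for $\alpha\geq1$]
The normalized curvature satisfies $k^2\leq1+2e^{2(t_0-t)}$, so $\frac{d}{dt}\log L=-\overline{|k|^{1+\alpha}}$ is bounded. If $T$ were finite, the unnormalized curvature would be bounded, which is impossible. Thus $T=\infty$, and $k\to1$ in $L^1$ because $\overline k=1$. Proposition \ref{prop:exist}(d), applied to the rescaled solution over $[t-1,t]$, bounds $\beta(k)$ in $H^1$ uniformly for $t\geq2$. Therefore $k\to1$ uniformly. Smoothness follows from Proposition \ref{prop:exist}(b).
\end{proof}

\section{Curvature bounds for powers less than one}\label{sec:curv}

In this section and the next, $0<\alpha<1$ and we use the unnormalized flow. The idea of bounding curvature from below by a comparison in the exterior region comes from \cite{AB2}, where it is applied to the isoperimetric profile when $\alpha=1$.

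\begin{proposition}\label{prop:curv}
There are $K,c>0$ such that the following hold on $[0,\omega)$.
\begin{enumerate}
\item[(a)] $k\geq-K$, and every chord lying outside $\Omega_\tau$ satisfies $d\geq c\ell$.
\item[(b)] $r(\tau)^{1+\alpha}\leq(1+\alpha)(\omega-\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Theta:[0,\infty)\to[0,\pi/2)$ be the inverse of the function
\[
\theta\mapsto2\theta\exp\int_0^\theta\left((\varphi\cot\varphi)^{-1/\alpha}-1\right)\frac{d\varphi}{\varphi},
\]
so that $x\Theta'=\Theta(\Theta\cot\Theta)^{1/\alpha}$. Put $\Psi(x)=\int_0^x\cos\Theta$. This function is increasing and strictly concave, with $\Psi=x-x^3/24+o(x^3)$ at $0$ and $\Psi/x\to0$ at infinity.

We prove (a) and (b) together. For (a), let $\tau_0=0$ and $U_\tau=\RR^2\setminus\Omega_\tau$. If (b) fails at some time $\tau_0$, comparison with a shrinking circle gives a disc $D_{2\rho}(x_0)$ contained in $\Omega_\tau$ for all $\tau\in[\tau_0,\omega)$. In that case let $U_\tau=\overline{\Omega}_\tau\setminus D_\rho(x_0)$.

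Regard $X$ as periodic on $\RR$. For $p<q$ let $\ell$ be the length of the arc $X([p,q])$. Let $d_U$ be the least length of a path in $U_\tau$ homotopic to this arc with fixed endpoints. Then $d_U\geq d$ and $d_U$ is continuous. On compact time intervals $d_U/\ell$ has a positive lower bound, because the $U_\tau$ are uniformly bi-Lipschitz to one another and $\Gamma_\tau$ generates their fundamental group. We claim that, for large $K$,
\begin{equation}\label{eq:dU}
d_U\geq K^{-1}\Psi(K\ell)\qquad\text{on }[\tau_0,\omega).
\end{equation}

By \eqref{eq:init} this holds at $\tau_0$. In case (b) we need one more condition on $K$. A competing path which touches $\partial D_\rho(x_0)$ has length at least $2\rho$. Counting its winding about $x_0$, it also has length at least $2\pi\rho\lfloor\ell/L(0)\rfloor-L(0)$. We take $K$ so large that the maximum of these two numbers exceeds $K^{-1}\Psi(K\ell)$ for all $\ell$.

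For $\eps>0$ set $\eps_\tau=\eps(1+\tau)$ and
\[
\psi(\ell,\tau)=K^{-1}\left(\Psi(K\ell+\eps_\tau)-\Psi(\eps_\tau)\right).
\]
For $\ell>0$ we have $\psi<K^{-1}\Psi(K\ell)$ and $\partial_\tau\psi<0$. On compact time intervals $d_U>\psi$ for small $\ell$, since $\psi'(0)<1$, and for large $\ell$, since $\psi/\ell\to0$. So if $d_U>\psi$ ever fails, there is a first time and a pair $p<q$ with $d_U=\psi$.

Consider a minimizing path for this pair. It avoids $\partial D_\rho(x_0)$. If it met $\Gamma_\tau$ at an intermediate point, a suitable lift $m\in\RR$ of that point would give
\[
d_U(p,q)=d_U(p,m)+d_U(m,q)\geq\psi(\ell(p,m))+\psi(\ell(m,q))>\psi(\ell(p,q)),
\]
because $\psi$ is increasing and strictly subadditive. Hence the path is a straight chord. It is transversal at both ends. Otherwise, moving an endpoint a distance $h$ along the curve in the direction of the chord would decrease $d_U$ by $h+o(h)$ and $\psi$ by at most $\psi'(0)h$. Therefore $d_U=d$ for nearby pairs and times, and Lemma \ref{lem:two} applies. Here $\theta=\Theta(K\ell+\eps_\tau)$ and
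\[
B=K\Theta'\sin\theta\leq\ell^{-1}\theta(\theta\cot\theta)^{1/\alpha}\sin\theta .
\]
It follows that $\partial_\tau d\geq-\cos\theta\,(2\theta)^{1+\alpha}\ell^{-\alpha}\geq\psi'\,\partial_\tau\ell$. As $\partial_\tau\psi<0$, the difference $d_U-\psi$ is strictly increasing in time at this point, a contradiction. Letting $\eps\to0$ proves \eqref{eq:dU}.

In case (a), \eqref{eq:dU} gives $d\geq c\ell$ for exterior chords. Short chords near a point with $k<0$ are exterior, so the expansions at $\ell=0$ give $k\geq-K$. In case (b), short chords near a point with $k>0$ lie in $U_\tau$, so $k$ is bounded above. With (a), this contradicts the maximality of $\omega$.
\end{proof}

\section{Convexity for powers less than one}\label{sec:convex}

Let $\cA\subset\RR^2\times S^1$ be the set of limits of sequences $(X,\nor)(p_j,\tau_j)$ with $k(p_j,\tau_j)<0$ and $\tau_j\to\omega$. Let $\cN$ be its projection to $S^1$. Both sets are compact, and our aim is to show that they are empty.

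The first lemma plays a role similar to that of Grayson's $\delta$-whisker lemma \cite{Gr}. It rests on the principle that two solutions acquire no new intersections \cite{Ang2}; we prove the version we need.

\begin{lemma}\label{lem:neck}
There is $\eps\in(0,1/2)$ with the following property. If $\tau,\tau'>0$ and each of $|\tau-\tau'|$, $|X(p,\tau)-X(q,\tau')|$ and $|\nor(p,\tau)+\nor(q,\tau')|$ is at most $\eps$, then
\[
k(p,\tau)+(1-\eps)k(q,\tau')\geq0 .
\]
\end{lemma}

\begin{proof}
First consider two smooth embedded solutions $X^1,X^2$, on a time interval $0\leq\sigma\leq\sigma_1$, of one of the regularized flows in Proposition \ref{prop:exist}(c). Let $\Omega^i_\sigma$ be the enclosed regions. We claim that, after translating $X^2$ by almost any vector, $\Omega^1_\sigma\cap\Omega^2_\sigma$ has no more components at $\sigma_1$ than at $0$.

By Sard's theorem we may assume that $0$ is a regular value of $X^1(p,\sigma)-X^2(q,\sigma)$, and that the curves are transversal at $\sigma=0$ and $\sigma=\sigma_1$. Near a tangency write them as graphs $u_1,u_2$ over the common tangent, and put $W=u_1-u_2$. Regularity means that $W_\sigma=\beta_n(u_1'')-\beta_n(u_2'')\neq0$ at the tangency. So $W''$ is nonzero and has the sign of $W_\sigma$. There are thus finitely many tangencies, each with local model $W=\pm(x^2+\sigma)$. If the outward normals agree, the intersection is locally $\{y<\min(u_1,u_2)\}$ and its topology does not change. If they are opposite, it is locally $\{u_2<y<u_1\}$, and either a component disappears or two local pieces join. This proves the claim.

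Now let $\lambda=(1-\eps)^{-1}$. Let $g$ be the orientation-preserving similarity of ratio $\lambda$ which takes $X(q,\tau')$ to $X(p,\tau)$ and the direction $\nor(q,\tau')$ to $-\nor(p,\tau)$. On bounded sets $g$ is within $O(\eps)$ of the identity. The curves $\Gamma'_\sigma=g\Gamma_{\sigma/\lambda^{1+\alpha}}$ solve \eqref{eq:flow}. Put $\tau''=\lambda^{1+\alpha}\tau'=\tau+O(\eps)$ and $\sigma_1=\min(\tau,\tau'')$, and compare
\[
\Gamma^1_\sigma=\Gamma_{\tau-\sigma_1+\sigma},\qquad\Gamma^2_\sigma=\Gamma'_{\tau''-\sigma_1+\sigma},\qquad0\leq\sigma\leq\sigma_1 .
\]
For small $\eps$, both curves at $\sigma=0$ are small normal graphs over $\Gamma_0$. So $\Omega^1_0\cap\Omega^2_0$ is connected, and this persists under $C^1$-small perturbations.

At $\sigma_1$ the curves touch, with $\Omega^1=\{y<u_1\}$ and $\Omega^2=\{y>u_2\}$ near the contact point $x=0$. If the conclusion fails, then $(u_1-u_2)''(0)>0$. Raise $\Omega^2$ slightly, so that $u_1-u_2$ is negative at $0$ and positive at two nearby points $\pm x_1$. Take a point of $\Omega^1\cap\Omega^2$ over each of $\pm x_1$, and suppose that a path in $\Omega^1\cap\Omega^2$ joins them. It can be closed up inside $\Omega^1$ by passing below the gap at $x=0$, or inside $\Omega^2$ by passing above it. Both loops have winding number zero about a point of the gap, since the $\Omega^i$ are Jordan domains. But their winding numbers differ by one. So $\Omega^1\cap\Omega^2$ is disconnected, and this too persists under $C^1$-small perturbations.

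Approximating both solutions by Proposition \ref{prop:exist}(c), we contradict the claim.
\end{proof}

We fix this $\eps$ for the rest of the section. Let $(o,\nu)\in\cA$, and apply the lemma with one fixed point of negative curvature $-\mu$, chosen close to $(o,\nu)$ at a time close to $\omega$. For $\tau$ near $\omega$ we obtain
\begin{equation}\label{eq:opp1}
k_q\geq\mu>0\quad\text{whenever $(X,\nor)(q,\tau)$ is within $\eps/2$ of $(o,-\nu)$.}
\end{equation}
If in addition $(X,\nor)(p,\tau)$ is within $\eps/2$ of $(o,\nu)$, a second application gives
\begin{equation}\label{eq:opp2}
k_p+(1-\eps/2)k_q\geq\eps\mu/2 .
\end{equation}

\begin{lemma}\label{lem:short}
There is $\delta>0$ such that, for each $(o,\nu)\in\cA$, the maximal length of an arc of $\Gamma_\tau$ on which $(X,\nor)$ stays within $\delta$ of $(o,\nu)$ tends to zero as $\tau\to\omega$. Moreover $\int_{\Gamma_\tau}\max(-k,0)\,ds\to0$.
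\end{lemma}

\begin{proof}
Take $\delta$ small compared with $\eps$, and take $\nu$ vertical. If the first assertion fails, there is $a\in(0,\delta]$ such that, at times arbitrarily close to $\omega$, such an arc contains the graph of a function $u$ over $[-a,a]$, after a translation. Here $|u'|\leq2\delta$. Put
\[
u_\kappa=u-\kappa(a^2-x^2)/2,\qquad0<\kappa\leq\kappa_0=\min(1,\eps\mu/4).
\]
For small $\kappa$ the region between $u_\kappa$ and $u$ lies in $\Omega_\tau$. For $\kappa=\kappa_0$ it contains a disc of fixed radius, so at late times it does not lie in $\Omega_\tau$, by Proposition \ref{prop:curv}(b). Hence for some first $\kappa\leq\kappa_0$ the graph of $u_\kappa$ touches $\Gamma_\tau$ at a point $q$ with $|x|<a$. Near $q$ the curve is a graph $v\leq u_\kappa$ with $\Omega_\tau$ above it. At $q$ we have $v'=u'+\kappa x$ and $v''\leq u''+\kappa$. If $p$ is the point of the graph of $u$ above $q$, this reads
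\[
(1+u'^2)^{3/2}k_p+(1+v'^2)^{3/2}k_q\leq\kappa .
\]
Both slopes are $O(\delta)$, and $k_q>0$ by \eqref{eq:opp1}. So $k_p+(1-\eps/2)k_q\leq\kappa_0$, contrary to \eqref{eq:opp2}.

For the second assertion let $\vartheta$ be the normal angle. The function $\vartheta+Ks$ is nondecreasing and has bounded total increase. So $\Gamma_\tau$ can be cut into a bounded number of arcs, on each of which $(X,\nor)$ oscillates by less than $\delta/2$. Since $k\geq-K$, failure of the assertion would give a sequence of such arcs with lengths bounded below, each containing a point with $k<0$. A subsequence would contradict the first assertion.
\end{proof}

The next lemma is where we use fast diffusion, that is, the fact that $\beta'(k)\to\infty$ as $k\to0$.

\begin{lemma}\label{lem:decay}
Let $\tau_j\to\omega$, and let $e_j\to e$ be unit vectors with $e,-e\notin\cN$. Suppose that $\Gamma_{\tau_j}$ lies in a strip perpendicular to $e_j$ of width $b_j$, where $b_j^2\leq C(\omega-\tau_j)$. Then $\cA$ is empty.
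\end{lemma}

\begin{proof}
Where $k<0$ the solution is smooth, and $\zeta=|k|^\alpha$ satisfies
\[
\zeta_\tau=a(\zeta_{ss}+k^2\zeta),\qquad a=\alpha|k|^{\alpha-1}.
\]
So $v=\exp(-K^{1+\alpha}\tau)\zeta$ satisfies $v_\tau\leq av_{ss}$ there. Extend $v$ by zero, and let $m(\tau)$ be its maximum. This is nonincreasing. Put $\gamma=(1-\alpha)/\alpha$.

We claim that for each $\eta>0$ there is $\eta'\in(0,1)$ such that, for all large $j$,
\begin{equation}\label{eq:drop}
m\left(\tau'+\eta b_j^2m(\tau')^\gamma\right)\leq(1-\eta')m(\tau')
\end{equation}
whenever $\tau'\geq\tau_j$ and the time on the left is less than $\omega$.

We may assume $m(\tau')>0$, and we write $b=b_j$. The curve stays in the strip, so $y=\ip{X}{e_j}/b+\mathrm{const}$ takes values in $[0,1]$. At points with $k<0$ and times $\tau\geq\tau'$ we have
\[
a\geq a_0:=c_0m(\tau')^{-\gamma},\qquad y_s^2\geq\frac{c_0}{b^2},\qquad|y_\tau-ay_{ss}|\leq\frac{\zeta}{b}\leq\frac{aK}{\alpha b},
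\]
with $c_0>0$ independent of $j$ and $\tau'$. The second inequality uses $\pm e\notin\cN$. Since the $b_j$ are bounded, for every sufficiently large constant $R$ the function
\[
G=\exp\left(Ry+\frac{c_0a_0R^2}{4b^2}(\tau-\tau')\right)
\]
satisfies $G_\tau<aG_{ss}$ at these points. Fix $R$ so large that also $R_1:=c_0^2\eta R^2/4\geq R+1$. On the time interval in \eqref{eq:drop} consider
\[
\Phi=m(\tau')\left(1-\tfrac12e^{-R-R_1}(G-e^R)\right).
\]
It is positive, it is at least $m(\tau')$ at time $\tau'$, and it satisfies $\Phi_\tau>a\Phi_{ss}$ where $v>0$. So $v\leq\Phi$ by the maximum principle. At the final time $G\geq e^{R+1}$, and \eqref{eq:drop} follows.

Choose $\eta$ so small that \eqref{eq:drop} applies with $\tau'=\tau_j$ for all large $j$. This shows that $m(\tau)\to0$ as $\tau\to\omega$. Now iterate \eqref{eq:drop} from $\tau_j$. The time steps have sum at most $Cb_j^2m(\tau_j)^\gamma$, which is less than $\omega-\tau_j$ for large $j$. So $m$ vanishes from some time before $\omega$ onwards.
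\end{proof}

To produce the strips we use a variant of Huisken's chord-arc ratio \cite{Hu}. Define $\phi$ on $[0,1]$ by $\phi(0)=\phi(1)=0$ and $\phi''=-c_\alpha(x(1-x))^{1/\alpha}$, with $c_\alpha>0$ chosen so that $\phi'(0)=1$. Then $\phi$ is symmetric about $1/2$, strictly concave, and satisfies $|\phi''|^\alpha\leq C\phi$. Put
\[
\chi(\tau)=\inf_{p\neq q}\frac{d}{L\phi(\ell/L)}\in(0,1].
\]
The ratio tends to $1$ at the diagonal, so $\chi$ is continuous and the infimum is attained when $\chi<1$.

\begin{lemma}\label{lem:chi}
The following hold.
\begin{enumerate}
\item[(a)] $r\geq c\chi L$.
\item[(b)] $\chi(\tau_2)^{1-\alpha}\geq\chi(\tau_1)^{1-\alpha}-C\int_{\tau_1}^{\tau_2}L^{-1-\alpha}d\tau$ for $\tau_1<\tau_2$.
\item[(c)] If $\cA$ is nonempty, then $\chi\geq cL$ for $\tau$ near $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Divide $\Gamma_\tau$ into three closed arcs of equal length. Let $V_i$ be the set of points of $\overline\Omega_\tau$ which have a nearest boundary point on the $i$th arc. These closed sets cover a topological triangle, and each contains the corresponding side. By Sperner's lemma they have a common point. Two of its three nearest points satisfy $\ell\geq L/3$, so $2r\geq\chi L\phi(1/3)$.

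(b) If $\chi<1$, apply Lemma \ref{lem:two} at a minimizing pair with $\psi(\ell)=\chi L\phi(\ell/L)$. It gives $\partial_\tau d\geq-C\chi^\alpha L^{-\alpha}\phi(\ell/L)$. The denominator $L\phi(\ell/L)$ is nonincreasing in time, since it is nondecreasing in both $L$ and $\ell\leq L/2$. So the lower left Dini derivative of $\chi$ is at least $-C\chi^\alpha L^{-1-\alpha}$. This also holds when $\chi=1$, and (b) follows.

(c) Suppose that $\chi/L\to0$ along $\tau_j\to\omega$. Then $\chi(\tau_j)\to0$. Let $(p_j,q_j)$ be minimizing pairs. By strict subadditivity of $\phi$, the open chord does not meet the curve. By Proposition \ref{prop:curv}(a), it is interior for large $j$. Lemma \ref{lem:two} gives
\begin{equation}\label{eq:pair}
d\leq\chi L,\qquad|\nor_{p_j}+\nor_{q_j}|\leq2\chi,\qquad k_{p_j}+k_{q_j}\leq C\chi/L\to0 .
\end{equation}
Passing to a subsequence, both points converge to a point $o$, and their normals converge to $\nu$ and $-\nu$.

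We show that $\pm\nu\notin\cN$. The convex hulls of the $\Gamma_\tau$ are nested. So if $L\to0$, then $\cA=\{o\}\times\cN$, and either of $\pm\nu\in\cN$ would make \eqref{eq:opp1} and \eqref{eq:opp2} contradict \eqref{eq:pair}.

Suppose instead that $L$ has a positive limit. By Lemma \ref{lem:short}, the normal angle of $\Gamma_{\tau_j}$ is within $o(1)$ of a nondecreasing function of arc length. By Helly's theorem a subsequence of the curves converges to a closed convex curve, possibly degenerate, of positive length. The normal angles converge locally uniformly on intervals where their limit is continuous. Both $\nu$ and $-\nu$ are support normals of the limit at $o$, so it is a doubly traversed segment perpendicular to $\nu$. If $(o',\pm\nu)\in\cA$, then $o'$ lies in all the convex hulls, and hence on this segment. The curves $\Gamma_{\tau_j}$ then contain arcs of fixed length on which $(X,\nor)$ is within $\delta$ of $(o',\pm\nu)$. This contradicts Lemma \ref{lem:short}.

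Thus, for large $j$, the normal angle of $\Gamma_{\tau_j}$ is nondecreasing whenever the normal lies in a fixed neighbourhood of $\pm\nu$. Its total increase is $2\pi$, so the points with normal $\nor_{p_j}$ form a single point or segment. The tangent line at $p_j$ therefore supports $\Gamma_{\tau_j}$, and the same holds at $q_j$. By \eqref{eq:pair}, the curve lies in a strip perpendicular to $e_j=\nor_{p_j}$ of width $b_j=3\chi L$. Part (a) and Proposition \ref{prop:curv}(b) give
\[
b_j^2\leq Cr(\tau_j)^2\leq Cr(\tau_j)^{1+\alpha}\leq C(\omega-\tau_j).
\]
Lemma \ref{lem:decay} now shows that $\cA$ is empty, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex} for $\alpha<1$]
Suppose that $\cA$ is nonempty. By Lemma \ref{lem:chi}, $r\geq cL^2$ near $\omega$. So $L\to0$, and $\cA=\{o\}\times\cN$ for some point $o$. By \eqref{eq:opp1}, the nonempty closed sets $\cN$ and $-\cN$ are disjoint. They cannot cover the connected set $S^1$, so there is $e$ with $\pm e\notin\cN$. Lemma \ref{lem:decay}, with strips of width $L$, then forces
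\begin{equation}\label{eq:fast}
\omega-\tau=o\left(L(\tau)^2\right).
\end{equation}
Define $\tau_n$ by $L(\tau_n)=2^{-n}$. By Lemma \ref{lem:chi}(b), \eqref{eq:fast} and Lemma \ref{lem:chi}(c),
\[
\chi(\tau_{n+1})^{1-\alpha}\geq\chi(\tau_n)^{1-\alpha}-o\left(2^{-n(1-\alpha)}\right)\geq(1-o(1))\chi(\tau_n)^{1-\alpha}.
\]
Hence $\chi(\tau_n)\geq2^{-o(n)}$. Proposition \ref{prop:curv}(b) and Lemma \ref{lem:chi}(a) now give
\[
\omega-\tau_n\geq c\,r(\tau_n)^{1+\alpha}\geq2^{-(1+\alpha)n-o(n)}.
\]
Since $\alpha<1$, this contradicts \eqref{eq:fast}. So $\cA$ is empty, and $\Gamma_\tau$ is convex for all $\tau$ near $\omega$.

Finally, Andrews \cite{A98} proved that for $\alpha\leq1$ the boundary of any bounded open convex set is the initial curve, in the Hausdorff sense, of a solution which is smooth with $k>0$ at positive times. Comparing with slightly enlarged and slightly reduced copies of that solution shows that it coincides with ours.
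\end{proof}

\section{Exponential convergence of the normalized flow}\label{sec:conv}

We use the following theorem for convex curves. A smooth embedded closed curve with $k>0$ shrinks to a point under \eqref{eq:flow}. After rescaling, it converges smoothly to a circle if $\alpha>1/3$ \cite{GH,A98,A03}, and to an ellipse if $\alpha=1/3$ \cite{ST,A96}. Theorem \ref{thm:convex} removes the convexity hypothesis.

\begin{corollary}\label{cor:grayson}
For every $\alpha>0$, a smooth embedded closed curve shrinks to a point under \eqref{eq:flow}. Modulo translations, the normalized curves converge smoothly to the unit circle if $\alpha>1/3$, and to an ellipse if $\alpha=1/3$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:main}(a) and (c)]
Let $\alpha>1/3$ and put $\gamma=3\alpha-1$. Since $L\to0$ and $\frac{d}{dt}\log L$ is bounded, $T=\infty$. For large $t$ regard $\rho=1/k$ as a function of the normal angle $\vartheta$. It satisfies
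\[
\rho_t=-(\rho^{-\alpha})_{\vartheta\vartheta}-\rho^{-\alpha}+\frac{\rho}{2\pi}\int_0^{2\pi}\rho^{-\alpha}d\vartheta .
\]
The function $v=\rho-1$ tends to zero smoothly and is orthogonal to $1$, $\cos\vartheta$ and $\sin\vartheta$. It solves
\[
v_t=\alpha v_{\vartheta\vartheta}+(1+\alpha)v+Q,
\]
where $|\int vQ|\leq C\|v\|_\infty\|v\|_{H^1}^2$ and $\|Q\|_{H^1}\leq C\|v\|_{C^3}^2$. On Fourier modes of order at least two the linear part has largest eigenvalue $-\gamma$, and its quadratic form controls $\|v\|_{H^1}^2$. So $\|v\|_{L^2}$ decays at every exponential rate less than $\gamma$. Interpolation with the bounded higher derivatives gives $\|v\|_{C^3}\leq Ce^{-2\gamma t/3}$. Duhamel's formula then gives $\|v\|_{H^1}\leq Ce^{-\gamma t}$, and hence $|k-1|\leq Ce^{-\gamma t}$.

If $|k|\leq1+\eta$ with $0\leq\eta\leq1$, then for $\ell\leq\pi$
\[
d\geq\int_{-\ell/2}^{\ell/2}\cos((1+\eta)s)\,ds\geq2\sin(\ell/2)-\eta\ell^3/6 .
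\]
On the other hand $\arctan z\leq z-2z^3/15$ on $[0,1]$, so for $\sigma\geq0$
\[
f(\ell,\sigma)\leq2\sin(\ell/2)-\frac{4}{15\pi^3}e^{-2\sigma}\ell^3 .
\]
Thus \eqref{eq:main} holds for some $\bar t$ and all $t\geq t_1$, for some $t_1$. Increasing $\bar t$ preserves this, and by \eqref{eq:init} it also gives \eqref{eq:main} on $[0,t_1]$. This proves (a).

For (c), start from the convex curve with $v=\eta\cos2\vartheta$ and $\eta$ small. The same energy estimate in $H^4$ gives $\|v\|_{H^4}\leq C\eta e^{-2\gamma t/3}$, with $C$ independent of $\eta$. By Duhamel's formula, the coefficient of $\cos2\vartheta$ in $e^{\gamma t}v$ converges to $\eta+O(\eta^2)\neq0$. As $v$ has mean zero, $\max k-1\geq ce^{-\gamma t}$ for large $t$. This rules out a larger coefficient in \eqref{eq:main}.

Finally, an estimate $d\geq f(\ell,\sigma(t))$ with $\sigma(t)\to\infty$ gives $k\leq1+o(1)$, and so forces convergence to a circle in $C^1$. This fails for $\alpha=1/3$, where ellipses shrink homothetically. It fails for $\alpha<1/3$, where there are convex solutions with unbounded isoperimetric ratio \cite{A02}.
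\end{proof}

\appendix
\section{Existence and approximation}

By a solution of \eqref{eq:flow} we mean a family of immersions onto $C^2$ curves with the following properties. The maps $X$ and $\partial_pX$ are continuous, the curvature is bounded on compact time intervals and continuous for $\tau>0$, and the equation holds for $\tau>0$. We construct it by regularizing the speed, as was done for $\alpha=1/3$ in \cite{AST}. Fix smooth odd functions $\beta_n$ with $\beta_n'>0$ and $\beta_n(k)=\beta(k)$ for $|k|\geq1/n$.

\begin{proposition}\label{prop:exist}
Each smooth embedding $X_0$ has a solution on a maximal interval $[0,\omega)$, unique as a family of curves. We have $\omega<\infty$, and the curvature is unbounded as $\tau\to\omega$. Moreover:
\begin{enumerate}
\item[(a)] The curves are embedded, their convex hulls decrease, and disjoint solutions stay disjoint. The length of an arc satisfies $\partial_\tau\ell=-\int|k|^{1+\alpha}ds$.
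\item[(b)] The family of curves is smooth near any point where $k\neq0$ and $\tau>0$.
\item[(c)] On compact time intervals the curves are uniform $C^1$ limits of the smooth solutions with speed $\beta_n(k)$ and the same initial curve.
\item[(d)] If $|k|\leq\Lambda$ and $L\leq\Lambda$ on $[\tau_0,\tau_0+\sigma]$, with $\tau_0>0$, then at time $\tau_0+\sigma$ we have $\int|\partial_s\beta(k)|^2ds\leq C(\alpha,\Lambda,\sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The flow with speed $z=\beta_n(k)$ has a smooth solution for as long as its curvature is bounded \cite{Ang1}. It satisfies
\[
k_\tau=z_{ss}+k^2z,\qquad\partial_\tau\,ds=-kz\,ds .
\]
So a bound $|k|\leq\Lambda$, with $\Lambda\geq1$, at one time gives $|k|\leq2\Lambda$ for a further time $c(\alpha)\Lambda^{-1-\alpha}$, uniformly in $n$.

Let $H_n'=\beta_n$ and $G_n'=k^2\beta_n\beta_n'$, with $H_n(0)=G_n(0)=0$. While curvature and length are bounded, integration by parts gives
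\begin{align*}
\frac{d}{d\tau}\int H_n(k)\,ds&\leq-\int z_s^2\,ds+C,\\
\frac{d}{d\tau}\int\left(z_s^2-2G_n(k)\right)ds&\leq-2\int\beta_n'(k)k_\tau^2\,ds+C\int z_s^2\,ds+C,
\end{align*}
with $C$ independent of $n$. The first inequality bounds $\int z_s^2$ at some time in each interval, and the second propagates this bound forward. This is (d) for the approximations.

Thus $z$, and hence $k$, is equicontinuous in $s$ at positive times. Since $\log|\partial_pX|$ has time derivative $-kz$, the maps $\partial_pX$ are equicontinuous in $p$. Since $X$ is uniformly Lipschitz in time, compactness then gives equicontinuity of $\partial_pX$ in time, and of $k$ in time for $\tau>0$. A subsequence therefore converges to a solution, with uniform convergence of curvature at positive times. The formula for $\partial_\tau\ell$ and (d) pass to the limit. Near a point with $k\neq0$ the approximations solve one fixed smooth uniformly parabolic equation, so interior regularity gives (b).

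Consider a positive local minimum of the distance between two solutions, or between two points of one solution. The second variation and the monotonicity of the odd function $\beta$ give $\partial_\tau d\geq0$ there. The curvature bound controls short arcs, so the rest of (a) follows, with lines as barriers for the convex hull. Comparison with a circle bounds the time of existence.

For uniqueness, let $\Gamma'_\tau$ be a second solution which agrees with $\Gamma_\tau$ at some time, and put $D=\max_{\Gamma'_\tau}\operatorname{dist}(\cdot,\Gamma_\tau)$. Suppose $D$ is small and positive. At a maximum point, measure both curvatures using the normal which points from $\Gamma_\tau$ to $\Gamma'_\tau$. Then $k'\geq k/(1+Dk)$. So the upper left Dini derivative of $D$ is at most
\[
\beta(k)-\beta(k')\leq\beta(k)\left(1-(1+Dk)^{-\alpha}\right)\leq CD,
\]
and $D$ stays zero. In particular the whole sequence of approximating curves converges.

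Finally, let $\omega$ be the supremum of the times up to which the approximations have uniformly bounded curvature for large $n$. Then (c) holds on $[0,\omega)$. If the limit had bounded curvature on $[0,\omega)$, convergence of curvature at a time close to $\omega$ would continue the approximations beyond $\omega$ with a uniform bound, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A96} B. Andrews, \emph{Contraction of convex hypersurfaces by their affine normal}, J. Differential Geom. \textbf{43} (1996), 207--230.

\bibitem{A98} B. Andrews, \emph{Evolving convex curves}, Calc. Var. Partial Differential Equations \textbf{7} (1998), 315--371.

\bibitem{A02} B. Andrews, \emph{Non-convergence and instability in the asymptotic behaviour of curves evolving by curvature}, Comm. Anal. Geom. \textbf{10} (2002), 409--449.

\bibitem{A03} B. Andrews, \emph{Classification of limiting shapes for isotropic curve flows}, J. Amer. Math. Soc. \textbf{16} (2003), 443--459.

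\bibitem{AB1} B. Andrews and P. Bryan, \emph{Curvature bound for curve shortening flow via distance comparison and a direct proof of Grayson's theorem}, J. Reine Angew. Math. \textbf{653} (2011), 179--187; arXiv:0908.2682.

\bibitem{AB2} B. Andrews and P. Bryan, \emph{A comparison theorem for the isoperimetric profile under curve-shortening flow}, Comm. Anal. Geom. \textbf{19} (2011), 503--539.

\bibitem{Ang1} S. Angenent, \emph{Parabolic equations for curves on surfaces I}, Ann. of Math. \textbf{132} (1990), 451--483.

\bibitem{Ang2} S. Angenent, \emph{Parabolic equations for curves on surfaces II}, Ann. of Math. \textbf{133} (1991), 171--215.

\bibitem{AST} S. Angenent, G. Sapiro and A. Tannenbaum, \emph{On the affine heat equation for non-convex curves}, J. Amer. Math. Soc. \textbf{11} (1998), 601--634.

\bibitem{AN} S. Avvakumov and G. Nivasch, \emph{Homotopic curve shortening and the affine curve-shortening flow}, arXiv:1909.00263.

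\bibitem{BLZ} P. Bryan, M. Langford and J. J. Zhu, \emph{Sharp distance comparison for curve shortening flow on the round sphere}, arXiv:2310.02649.

\bibitem{CZ} K.-S. Chou and X.-P. Zhu, \emph{The Curve Shortening Problem}, Chapman \& Hall/CRC, 2001.

\bibitem{Ed} N. Edelen, \emph{Noncollapsing of curve-shortening flow in surfaces}, Int. Math. Res. Not. (2015), 10143--10153.

\bibitem{GH} M. Gage and R. S. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. \textbf{23} (1986), 69--96.

\bibitem{Gr} M. A. Grayson, \emph{The heat equation shrinks embedded plane curves to round points}, J. Differential Geom. \textbf{26} (1987), 285--314.

\bibitem{Ha} R. S. Hamilton, \emph{Isoperimetric estimates for the curve shrinking flow in the plane}, in Modern Methods in Complex Analysis, Ann. of Math. Stud. \textbf{137} (1995), 201--222.

\bibitem{Hu} G. Huisken, \emph{A distance comparison principle for evolving curves}, Asian J. Math. \textbf{2} (1998), 127--133.

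\bibitem{LZ} M. Langford and J. J. Zhu, \emph{A distance comparison principle for curve shortening flow with free boundary}, arXiv:2302.14258.

\bibitem{ST} G. Sapiro and A. Tannenbaum, \emph{On affine plane curve evolution}, J. Funct. Anal. \textbf{119} (1994), 79--120.

\end{thebibliography}

\end{document}
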